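\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\n}{\nabla}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}

\title[The Euclidean dimension bound on K\"ahler Ricci shrinkers]{The Euclidean dimension bound on gradient K\"ahler Ricci shrinkers beyond a linear threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a complete gradient K\"ahler Ricci shrinker of complex dimension $m$, the holomorphic functions of growth order at most $d$ form a space of dimension at most $\binom{m+d}{m}$ for every real $d\geq C_0m$, where $C_0$ is an absolute constant. Equality characterizes the Gaussian soliton. There is no curvature assumption, and $m$ may be replaced by the number of independent functions in the space. The proof reduces the estimate to a sharp inequality between the centroid of a convex body and its lattice points.
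\end{abstract}

\maketitle

\section{Introduction}

Yau asked whether nonnegative curvature limits the number of harmonic or holomorphic functions with a given polynomial growth. For harmonic functions, finite dimensionality under nonnegative Ricci curvature is due to Colding and Minicozzi \cite{CM}, with another proof by Li \cite{Li}. On a complete K\"ahler manifold $M$ of complex dimension $m$, let $\cO_d$ be the space of holomorphic functions with $|u|\leq C_u(1+r)^d$, where $r$ is the distance to a fixed point. The sharp comparison $\dim\cO_d(M)\leq\dim\cO_d(\C^m)$ was proved by Ni \cite{Ni} and Chen, Fu, Yin and Zhu \cite{CFYZ} for nonnegative bisectional curvature, and by Liu \cite{Liu} for nonnegative holomorphic sectional curvature. For nonnegative Ricci curvature, H.~Wang \cite{Wa} recently obtained the bound $C(m)(1+d)^m$.

This paper concerns complete gradient K\"ahler Ricci shrinkers $(M,g,f)$. Thus $M$ is a connected complete K\"ahler manifold with
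\[
Ric+\n\n f=\tfrac12 g,
\]
and $\n f$ is real holomorphic. The model is the Gaussian soliton on $\C^m$. For real $d\geq 0$ we write $\binom{m+d}{m}=\prod_{i=1}^m(1+d/i)$, which equals $\dim\cO_d(\C^m)$ when $d$ is an integer.

\begin{question}\label{q}
Does $\dim\cO_d\leq\binom{m+d}{m}$ hold on every complete gradient K\"ahler Ricci shrinker, with equality only on the Gaussian soliton when $d>0$?
\end{question}

Munteanu and J.~Wang \cite{MW} proved that $\dim\cO_d$ is finite. He and Ou \cite[Theorem 1.1]{HO} bounded it by a count of eigenvalues of the $f$-Laplacian, and deduced a positive answer to Question \ref{q} for $d=1$. As they point out, their bound is not sharp for higher growth orders. They also proved $\dim\cO_d\leq Cd^{2m-1}$ under curvature assumptions; see \cite{HO2} for further results. The algebraicity theorem of Sun and Zhang \cite{SZ} implies $\dim\cO_d=O(d^m)$, with a constant depending on the soliton.

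Our main theorem answers Question \ref{q} whenever $d/m$ exceeds an absolute constant.

\begin{thm}\label{thm:main}
There are absolute constants $C_0$ and $C$ such that the following hold on every complete gradient K\"ahler Ricci shrinker $(M,g,f)$ of complex dimension $m$.
\begin{itemize}
\item[(a)] For every real $d\geq C_0m$,
\[
\dim_\C\cO_d\leq\binom{m+d}{m}.
\]
Equality holds if and only if $d$ is an integer and $M$ is the Gaussian soliton.
\item[(b)] Let $n$ be the largest number of functions in $\cO_d$ whose differentials are linearly independent at some point. If $n\geq1$ and $d\geq C_0n$, then
\[
\dim_\C\cO_d\leq\binom{n+d}{n}.
\]
Equality holds if and only if $d$ is an integer and $M$ splits off a Gaussian factor $\C^n$, holomorphically and isometrically.
\item[(c)] Let $\nu=\liminf_{t\to\infty}\dim_\C\cO_t/\binom{m+t}{m}$. For every $d\geq C_0m$,
\[
\dim_\C\cO_d\leq\Big(\nu+\frac{C}{\log(d/m)}\Big)\binom{m+d}{m}.
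\]
\end{itemize}
\end{thm}

We do not settle Question \ref{q} in the range $1<d<C_0m$. For integers $d$ in this range we only obtain $\dim\cO_d\leq\binom{n+1+d}{n+1}$, which implies the desired inequality when $n<m$.

The proof starts from an idea in the work of Lyu and Zhang \cite{LZ} on anticanonical sections of Fano manifolds, which they trace back to Ran: the determinant of the jet filtration controls the average vanishing order at a general point. On a $K$-semistable Fano manifold this gives the sharp dimension bound at once. On a shrinker it bounds the average vanishing order on $\cO_d$ by $d$, whereas a direct count would require $\frac{n}{n+1}d$. We recover the factor $\frac n{n+1}$ asymptotically, for high powers of $\cO_d$, as a bound on the centroid of a Newton--Okounkov body. This is the kind of information used in Fujita's volume bound \cite{Fu}.

The main difficulty is to return from this asymptotic information to $\cO_d$ itself without any loss. Our second theorem does so. For $x\in\R^n_+=[0,\infty)^n$ put $|x|=x_1+\dots+x_n$, and let $\Sigma=\{x\in\R^n_+:|x|\leq1\}$.

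\begin{thm}\label{thm:lattice}
There are absolute constants $C_0$ and $C$ with the following property. Let $n\geq1$ and $d\geq C_0n$. Let $K$ be a compact convex set with $\Sigma\subset K\subset\R^n_+$, and let $A\subset K\cap\Z^n$. Suppose that
\begin{equation}\label{eq:hyp}
\int_K|x|\,dx\leq\frac{n}{n+1}\,d\,\vol(K)\qquad\text{and}\qquad\sum_{a\in A}|a|\leq d\,\#A.
\end{equation}
Then $\#A\leq\binom{n+d}{n}$, with equality only if $d$ is an integer, $K=d\Sigma$ and $A=K\cap\Z^n$. Moreover,
\begin{equation}\label{eq:volume}
\#A\leq\Big(\frac{n!\vol(K)}{d^n}+\frac{C}{\log(d/n)}\Big)\binom{n+d}{n}.
\end{equation}
\end{thm}

The threshold here has the optimal order, since Theorem \ref{thm:lattice} fails for every $C_0<1$. When $d/n$ is bounded, $\binom{n+d}{n}$ exceeds $\vol(d\Sigma)$ by a factor exponential in $n$, so lattice points cannot be counted by volume. Instead we compare, on each slice $\{|x|=k\}$, the \emph{proportion} of lattice points lying in $K$ with the \emph{proportion} of volume lying in $K$. For lattice point bounds under a different centroid condition, see Berg and Henk \cite{BH}.

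Section 2 constructs $K$ and $A$ from a shrinker. Section 3 proves Theorem \ref{thm:lattice} and uses no differential geometry. Section 4 treats the equality case and completes the proof of Theorem \ref{thm:main}.

\section{Holomorphic tensors and vanishing orders}

Write $\Delta_f=\Delta-\langle\n f,\n\,\cdot\,\rangle$, and let $\Omega$ be the holomorphic cotangent bundle. A holomorphic function or covariant tensor $W$ is \emph{homogeneous of degree $w\in\R$} if $\mathcal L_{\n f}W=\frac w2W$. We use three known facts, none of which needs a curvature assumption.
\begin{itemize}
\item The function $f$ is proper and bounded below, and $\int_Me^{-f}dv<\infty$ (Cao and Zhou \cite{CZ}).
\item $\int_M|Ric|^2e^{-f}dv<\infty$ (Munteanu and Sesum \cite{MS}).
\item The space $\cO_d$ is finite dimensional, and is spanned by homogeneous functions with degrees in $[0,d]$ (He and Ou \cite[Theorem 1.1(a),(b)]{HO}).
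\end{itemize}

\begin{lem}\label{lem:tensor}
Let $W\not\equiv0$ be a holomorphic section of $\Omega^{\otimes\kappa}$, homogeneous of degree $w$. Then the distribution $\mu_W=\Delta_f\log|W|^2+(w-\kappa)$ is a nonnegative measure. On $\{W\neq0\}$ its density is $2|\n^\perp W|^2/|W|^2$, where $\n^\perp W$ is the part of $\n W$ orthogonal to $W$. Moreover,
\begin{equation}\label{eq:mass}
\int_Me^{-f}d\mu_W=(w-\kappa)\int_Me^{-f}dv.
\end{equation}
In particular $w\geq\kappa$.
\end{lem}

\begin{proof}
Let $Ric$ act on tensors as a derivation. On $\{W\ne0\}$ put $\psi=\log|W|^2$ and $R_W=\langle Ric\cdot W,W\rangle/|W|^2$. The Bochner formula gives
\[
\Delta\psi=2|\n^\perp W|^2/|W|^2+2R_W .
\]
By the soliton equation, $\mathcal L_{\n f}W=\n_{\n f}W+\frac\kappa2W-Ric\cdot W$. Hence
\begin{equation}\label{eq:radial}
\langle\n f,\n\psi\rangle=w-\kappa+2R_W .
\end{equation}
Subtracting gives the stated density. Locally $\psi$ is the sum of a plurisubharmonic function and a smooth one. So $\psi\in W^{1,1}_{loc}$, and $\Delta\psi$ is a measure whose restriction to the null set $\{W=0\}$ is nonnegative. Thus $\mu_W\geq0$.

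Let $\eta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then
\[
\int_M\eta(f/T)\,e^{-f}\,\Delta_f\psi=-\frac1T\int_M\eta'(f/T)\langle\n f,\n\psi\rangle e^{-f}dv .
\]
By \eqref{eq:radial} and the integrability of $(1+|Ric|)e^{-f}$, the right side tends to $0$ as $T\to\infty$. Monotone convergence gives \eqref{eq:mass}.
\end{proof}

Let $V$ be a finite dimensional space spanned by homogeneous holomorphic functions, and let $w(V)$ be the sum of the degrees in a homogeneous basis. Let $F^j_x\subset V$ consist of the functions vanishing to order at least $j$ at $x$. Outside a proper analytic subset, all the dimensions $\dim F_x^j$ are minimal. We call such points \emph{general} for $V$, and at a general point we set
\[
r_j=\dim F^j_x/F^{j+1}_x,\qquad\kappa(V)=\sum_jj\,r_j .
\]
The next lemma is the analogue for shrinkers of the jet filtration bound in \cite{LZ}.

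\begin{lem}\label{lem:wronskian}
There is a nonzero holomorphic section $W_V$ of $\Omega^{\otimes\kappa(V)}$ which is homogeneous of degree $w(V)$. Consequently $\kappa(V)\leq w(V)$.
\end{lem}

\begin{proof}
Over the general points the $F^j$ are holomorphic bundles, and taking the leading Taylor term embeds $F^j/F^{j+1}$ in $\operatorname{Sym}^j\Omega$. We obtain an embedding
\[
\det V\cong\bigotimes_j\det(F^j/F^{j+1})\longrightarrow\bigotimes_j\Lambda^{r_j}\operatorname{Sym}^j\Omega\subset\Omega^{\otimes\kappa(V)} .
\]
Let $W_V$ be the image of $u_1\wedge\dots\wedge u_N$, where $u_1,\dots,u_N$ is a basis of $V$.

In holomorphic coordinates, the components of $W_V$ are constant multiples of the determinants $\det(\partial^{a_l}u_i)$ in which exactly $r_j$ of the multi-indices $a_1,\dots,a_N$ have length $j$. Indeed, in a basis adapted to the filtration at a given general point these matrices are block triangular. Hence $W_V$ extends holomorphically to $M$.

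The flow of $\n f$ is biholomorphic, preserves $V$, and acts on $\det V$ by $e^{t\,w(V)/2}$. The construction commutes with this flow, so $W_V$ has degree $w(V)$. Now apply Lemma \ref{lem:tensor}.
\end{proof}

From now on $V=\cO_d$, and $n\geq1$ is as in Theorem \ref{thm:main}(b). Let $V^l$ be the span of the products of $l$ elements of $V$. Since $1\in V$, we have $\C=V^0\subset V^1\subset V^2\subset\cdots$. The degrees occurring in $V^j$ are at most $jd$, so
\begin{equation}\label{eq:powers}
\kappa(V^l)\leq w(V^l)\leq\sum_{j=1}^ljd\,(\dim V^j-\dim V^{j-1})=d\Big(l\dim V^l-\sum_{j=0}^{l-1}\dim V^j\Big).
\end{equation}

Choose a point $x_0$ which is general for every $V^l$, and at which the differentials of $V$ have rank $n$. Take coordinates $z_1,\dots,z_m$ centered at $x_0$ with $z_1,\dots,z_n\in V$. Near $x_0$, every element of $V^l$ is a power series in $z_1,\dots,z_n$. Order the exponents first by length and then lexicographically. Let $A_l\subset\Z^n_{\geq0}$ be the set of smallest exponents of nonzero elements of $V^l$. Then
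\[
\#A_l=\dim V^l,\qquad\sum_{a\in A_l}|a|=\kappa(V^l),\qquad A_l+A_{l'}\subset A_{l+l'},\qquad\Sigma\cap\Z^n\subset A_1 .
\]
The closure $K$ of $\bigcup_{l\geq1}A_l/l$ is therefore a convex set containing $\Sigma$. It is a Newton--Okounkov body in the sense of \cite{KK,LM}.

\begin{prop}\label{prop:body}
The set $K$ is compact, and $K$ and $A=A_1$ satisfy \eqref{eq:hyp}.
\end{prop}

\begin{proof}
The second inequality in \eqref{eq:hyp} follows from \eqref{eq:powers} with $l=1$.

Let $Q$ be a compact subset of the interior of $K$. We recall why $lQ\cap\Z^n\subset A_l$ for large $l$. Choose $l_0$ so that $Q$ lies in the interior of $P=\operatorname{conv}(A_{l_0})/l_0$, and put $c=\sum_{a\in A_{l_0}}|a|$. For large $l$ we have $lQ\subset(l-c)P$. A lattice point of $lQ$ can then be written as $\sum_{a\in A_{l_0}}t_aa$, with $t_a\geq0$ and $\sum t_a=(l-c)/l_0$. Here $\sum\lfloor t_a\rfloor a\in A_{l-c}$. The remainder is a nonnegative integer vector of length at most $c$, so it lies in $A_c$. This proves the inclusion.

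By \eqref{eq:powers}, at least half of the points of $A_l$ have length at most $2ld$. So $\#A_l=O(l^n)$, and the inclusion shows that $\vol(K)<\infty$. A convex set with nonempty interior and finite volume is bounded. Since also $A_l\subset lK$, we get
\[
l^{-n}\dim V^l\to\vol(K),\qquad l^{-n-1}\kappa(V^l)\to\int_K|x|\,dx .
\]
Dividing \eqref{eq:powers} by $l^{n+1}$ and letting $l\to\infty$ gives the first inequality in \eqref{eq:hyp}.
\end{proof}

\section{Lattice points in convex bodies}

In this section $c$ and $C$ denote positive absolute constants. The first lemma compares the two proportions on one slice. Its error term vanishes when the convex set fills the slice, which is what makes a sharp final estimate possible.

\begin{lem}\label{lem:slice}
Let $j,k\geq1$ be integers, and let $T_{j,k}=\{x\in\R_+^{j+1}:|x|=k\}$. If a closed convex set $L\subset T_{j,k}$ occupies the proportion $q$ of the $j$-dimensional volume of $T_{j,k}$, then
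\[
\#(L\cap\Z^{j+1})\leq\binom{j+k}{j}q+241\binom{j+k-1}{j-1}(1-q).
\]
\end{lem}

\begin{proof}
Write $\#L$ for the number of lattice points in $L$. Put
\[
\Phi(q)=1+\sqrt q-2q,\quad\alpha=\binom{j+k-1}{j},\quad\beta=\binom{j+k-2}{j-1},\quad c_j=80\Big(2-\frac1j\Big).
\]
We have $1-q\leq\Phi(q)\leq\frac32(1-q)$ on $[0,1]$. So it suffices to prove
\begin{equation}\label{eq:induction}
\#L\leq F_{j,k}(q):=\binom{j+k}{j}-\alpha(1-q)+c_j\beta\,\Phi(q),
\end{equation}
which we do by induction on $j+k$.

For $j=1$, \eqref{eq:induction} follows from $\#L\leq kq+1$. It is trivial if $c_j\beta\geq\alpha$, which includes the case $k=1$. Since $\beta/\alpha=j/(j+k-1)$, we may therefore assume
\[
j\geq2,\qquad\epsilon:=\frac j{k-1}<\frac1{c_j-1}.
\]
By slightly enlarging $L$ and using continuity, we may also assume $q>0$.

Let $q_i$ be the proportion of the facet $\{x_i=0\}$ occupied by $L$. For $z\in L$, the pyramids with apex $z$ over the sets $L\cap\{x_i=0\}$ do not overlap, so $\sum_iq_iz_i/k\leq q$. Hence there is an $i$ with $q_i=(1-\delta)q$ for some $\delta\in[0,1]$. Put
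\[
L_0=L\cap\{x_i=0\},\qquad L_1=L\cap\{x_i\geq1\}.
\]
We regard these as subsets of $T_{j-1,k}$ and $T_{j,k-1}$, and we have $\#L=\#L_0+\#L_1$.

By the Brunn--Minkowski inequality, $t\mapsto\vol(L\cap\{x_i\geq t\})^{1/j}$ is concave as long as this set is nonempty. Its logarithmic right derivative at $0$ is $-(1-\delta)/k$. So the proportion $q^+$ of $T_{j,k-1}$ occupied by $L_1$ satisfies
\begin{equation}\label{eq:qplus}
q^+\leq q\Big(1+\frac{\delta}{k-1}\Big)^j\leq q\,(1+\epsilon\delta+\epsilon^2\delta^2).
\end{equation}

Let $F_0=F_{j-1,k}$ and $F_1=F_{j,k-1}$, with coefficients $\alpha_0,\beta_0$ and $\alpha_1,\beta_1$. Pascal's rule gives
\[
F_0(q)+F_1(q)=F_{j,k}(q)-\frac{80}{j(j-1)}\beta_0\Phi(q).
\]
Both functions are concave, and their values at $1$ are the total numbers of lattice points in the two simplices. If $F_1'(q)\leq0$, then
\[
\#L_1\leq F_1(1)\leq F_1(q),\qquad\#L_0\leq\min\{F_0(q_i),F_0(1)\}\leq F_0(q),
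\]
and \eqref{eq:induction} follows.

If $F_1'(q)>0$, we use \eqref{eq:qplus} and $\sqrt{1-\delta}\leq1-\delta/2-\delta^2/8$ to obtain
\begin{align*}
\#L_1&\leq F_1(q)+\big(\alpha_1+c_j\beta_1\Phi'(q)\big)\,q\epsilon(\delta+\epsilon\delta^2),\\
\#L_0&\leq F_0(q)-\big(\alpha_0+c_{j-1}\beta_0\Phi'(q)\big)\,q\delta-10\beta_0\sqrt q\,\delta^2 .
\end{align*}
The coefficients satisfy
\[
\epsilon\alpha_1=\alpha_0,\quad\epsilon\alpha_0\leq3\beta_0,\quad\epsilon\beta_1=\frac{j\beta_0}{j-1},\quad\frac{jc_j}{j-1}-c_{j-1}=\frac{160}{j-1},\quad\frac{jc_j\epsilon}{j-1}\leq3 .
\]
Also $q\Phi'(q)\leq\frac12y\sqrt q$, where $y=\max\{1-4\sqrt q,0\}$. Adding the two estimates gives
\begin{align*}
\frac{\#L-F_{j,k}(q)}{\beta_0}&\leq\sqrt q\,\Big(\frac{80y\delta}{j-1}-5\delta^2\Big)-\frac{80\,\Phi(q)}{j(j-1)}\\
&\leq\frac{320\,y^2\sqrt q}{(j-1)^2}-\frac{80\,\Phi(q)}{j(j-1)} .
\end{align*}
This is nonpositive if $y=0$. If $y>0$, then $\Phi(q)\geq1$ and $y^2\sqrt q\leq\frac1{16}$, so it is again nonpositive.
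\end{proof}

Now let $K$ and $A$ be as in Theorem \ref{thm:lattice}, with $n\geq2$. Let $\phi$ be the gauge of $K$, that is, the convex function on $\R_+^n$, homogeneous of degree one, with $K=\{\phi\leq1\}$. Let $X$ be a vector of $n$ independent exponential random variables of mean $1$. Then $X/|X|$ is uniformly distributed on $T_{n-1,1}$. Define
\[
Y=\frac{|X|}{\phi(X)},\qquad q(r)=\PP(Y\geq r).
\]
Thus $q(r)$ is the proportion of the slice $\{|x|=r\}$ occupied by $K$. Its discrete counterpart is
\[
p_k=\frac{\#\{a\in A:|a|=k\}}{N_k},\qquad N_k=\binom{n-1+k}{n-1}.
\]
Lemma \ref{lem:slice} does not show that $p_k$ tends to zero with $q(k)$, and indeed a hyperplane can contain many lattice points. The next lemma supplies such decay when a lower slice is almost full.

\begin{lem}\label{lem:tail}
There is an absolute constant $\delta_0\in(0,\frac1{10}]$ with the following property. If $r\geq40n$ and $q(r)\geq1-\delta_0$, then every integer $k\geq r$ satisfies
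\[
p_k\leq8\,q\Big(\frac{k+r}2\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
For $0<t\leq\frac1{20}$, split $X/t=a^t+Z^t$ into its integer and fractional parts, coordinate by coordinate. The two parts are independent, and $\PP(a^t=a)=e^{-t|a|}(1-e^{-t})^n$. The coordinates of $Z^t$ are independent, with density $te^{-tz}/(1-e^{-t})\geq\frac12$ on $[0,1]$.

\medskip
\noindent\emph{Claim.} For every closed convex cone $\mathcal C$, we have $\PP(Z^t\notin\mathcal C)\leq C\,\PP(X\notin\mathcal C)$.

\medskip
\noindent\emph{Proof of Claim.} We couple the two laws in a different way, using Khinchin's representation of decreasing densities. Let $U$ be uniform on $[0,1]$, and let $\Gamma$ and $\Theta$ be independent of $U$. If $\Gamma$ has density $se^{-s}$, then $U\Gamma$ is exponential. If $\Theta$ has an atom of mass $t/(e^t-1)$ at $1$, and density $t^2se^{-ts}/(1-e^{-t})$ on $(0,1)$, then $U\Theta$ has the law of $Z^t_1$.

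Put $\lambda=2/\E\Theta\in[2,2.1]$. The density of $\lambda\Theta$ on the event $\{\Theta<1\}$ is at most $\frac12se^{-s}$. We may therefore couple $\Gamma$ and $\Theta$ so that $\Gamma=\lambda\Theta$ whenever $\Theta<1$. Conditionally on $\Theta=1$, the density of $\Gamma$ then lies between $\frac12se^{-s}$ and $2se^{-s}$. Its conditional mean is $\lambda$, because $\E\Gamma=2=\lambda\E\Theta$. Its conditional variance is at least $1$, and its fourth moment is bounded.

Take $n$ independent copies of $(U,\Theta,\Gamma)$, and set $Z'_i=U_i\Theta_i$ and $X'_i=U_i\Gamma_i$. Condition on all $U_i$ and $\Theta_i$. If $Z'\notin\mathcal C$, choose a linear function $\ell$ with $\ell\leq0$ on $\mathcal C$ and $\ell(Z')>0$. Then $\ell(X')=\lambda\ell(Z')+\xi$, where $\xi$ is a sum of independent centered variables and $\E\xi^4\leq C(\E\xi^2)^2$. H\"older's inequality gives $\E\max\{\xi,0\}=\frac12\E|\xi|\geq c(\E\xi^2)^{1/2}$, so $\PP(\xi\geq0)\geq c$ by Cauchy--Schwarz. Thus $X'\notin\mathcal C$ with conditional probability at least $c$, which proves the Claim.

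\medskip
Apply the Claim to $\mathcal C=\{x\in\R^n_+:\phi(x)\leq|x|/r\}$, for which $\PP(X\in\mathcal C)=q(r)$. If $\delta_0$ is small, we get $\PP(Z^t\in\mathcal C)\geq\frac12$.

Let $E_t$ be the event $\{|a^t|=k\}$. If $E_t$ occurs with $a^t\in A$ and $Z^t\in\mathcal C$, then
\[
Y=\frac{k+|Z^t|}{\phi(a^t+Z^t)}\geq\frac{k+|Z^t|}{1+|Z^t|/r}=r+\frac{k-r}{1+|Z^t|/r}\geq\frac{k+r}2 .
\]
Given $E_t$, this happens with probability at least $p_k/2$. So the variable $\Lambda=\int_0^{1/20}\mathbf 1_{E_t}\,\frac{dt}t$ satisfies
\[
\frac{p_k}{2}\,\E\Lambda\leq\E\big[\Lambda\,\mathbf 1_{\{Y\geq(k+r)/2\}}\big]\leq(\E\Lambda^2)^{1/2}\,q\Big(\frac{k+r}2\Big)^{1/2}.
\]
It remains to show that $\E\Lambda^2\leq16(\E\Lambda)^2$.

The function $(k+n)N_ke^{-(k+1)t}(1-e^{-t})^{n-1}$ is a probability density on $(0,\infty)$, with mean $\sum_{i=1}^n\frac1{k+i}\leq\frac1{40}$. At least half of its mass therefore lies in $(0,\frac1{20}]$. Since $(1-e^{-t})/t\geq e^{-t}$, we obtain $\E\Lambda\geq\frac1{2(k+n)}$.

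Next let $t'=te^{-s}$ with $s>0$. Given $E_t$, the event $E_{t'}$ requires $a^{t'}=a^t$, that is,
\[
Z^t_i<1-(a^t_i+1)(1-e^{-s})\qquad\text{for all }i.
\]
As some $a_i^t\geq1$, this forces $s\leq\log2$, and then $1-e^{-s}\geq s/2$. Hence $\PP(E_{t'}\mid E_t)\leq e^{-(k+n)s/4}$. Integrating in $s$ gives $\E\Lambda^2\leq\frac8{k+n}\E\Lambda\leq16(\E\Lambda)^2$.
\end{proof}

We also need two consequences of the Brunn--Minkowski inequality. First, $y\mapsto q(1/y)$ is log-concave, since it measures the sublevel sets of $\phi$ on $T_{n-1,1}$. For $k\geq1$ the harmonic mean of $k$ and $k+1$ exceeds $k+\frac18$, so
\begin{equation}\label{eq:mid}
q(k+\tfrac18)\geq\sqrt{q(k)q(k+1)} .
\end{equation}
Second, $r\mapsto r^{n-1}q(r)$ is log-concave, since it measures the slices of $K$. Suppose that $r_0\geq d/2$, $0<r_1-r_0\leq d/(4n)$ and $q(r_0)\geq\frac9{10}$. Then $(r_1/r_0)^{n-1}/q(r_0)\leq2$, and therefore
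\begin{equation}\label{eq:decay}
q(r)\leq\big(2q(r_1)\big)^{(r-r_0)/(r_1-r_0)}\qquad\text{for }r\geq r_1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
If $n=1$, then $K=[0,y]$ with $y\leq d$, and all assertions are clear. Let $n\geq2$, and put
\[
\rho=\frac dn,\qquad B(y)=\binom{n+y}{n},\qquad b=\frac{B(d)}{\rho}.
\]
We assume throughout that $\rho$ exceeds a sufficiently large absolute constant. We have $N_k=\frac n{n+k}B(k)$ and $\frac n{n+y}\leq(\log B)'(y)\leq\frac ny$, and $N_k$ is increasing in $k$. Hence
\begin{equation}\label{eq:sizes}
N_k\leq b\,e^{\max\{k-d,0\}/\rho}\ \text{ for all }k,\qquad B'(k)\geq N_k\geq cb\ \text{ for }k\geq d-\rho .
\end{equation}

\medskip
\noindent\emph{Step 1: two gains and one error.} Set $u=n\log(Y/d)$. In polar coordinates, $\E e^u=n!\vol(K)/d^n$, and the first inequality in \eqref{eq:hyp} reads $\E[Y^n(Y-d)]\leq0$. Since $u\leq n(Y/d-1)$, it follows that $\E[ue^u]\leq0$. Define
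\[
H=\E\big[ue^u-e^u+1\big],\qquad\text{so that}\qquad\E e^u\leq1-H .
\]
Since $ue^u-e^u+1\geq\frac14\min\{u^2,1\}$, we have
\begin{equation}\label{eq:cheb}
\PP(|Y-d|\geq t)\leq16H\rho^2/t^2\qquad\text{for }0<t\leq\rho .
\end{equation}
Let $\gamma=\frac1n\sum_{i=1}^n\frac d{d+i}$, so that $1-1/\rho\leq\gamma\leq1$. The AM--GM inequality and convexity give
\begin{equation}\label{eq:amgm}
\frac{B(Y)}{B(d)}=\prod_{i=1}^n\frac{Y+i}{d+i}\leq\Big(1-\gamma+\gamma\frac Yd\Big)^n\leq1-\gamma+\gamma e^u .
\end{equation}
In particular $\E B(Y)\leq(1-H/2)B(d)$. Note that $\sum_kN_kq(k)=\E B(\lfloor Y\rfloor)$, and put
\[
G=\frac{\E\big[B(Y)-B(\lfloor Y\rfloor)\big]}b\geq0,\qquad e_k=\frac{N_k\,(p_k-q(k))}{b},\qquad\mathcal E=\sum_{k\geq0}e_k .
\]
Then
\begin{equation}\label{eq:balance}
\#A=\E B(Y)+b(\mathcal E-G)\leq B(d)+b\Big(\mathcal E-G-\frac{\rho H}2\Big).
\end{equation}

If $H=0$, then $K=d\Sigma$ and $\#A\leq B(\lfloor d\rfloor)$, so the bound and its equality case are clear. Apart from \eqref{eq:volume}, it therefore suffices to prove
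\begin{equation}\label{eq:goal}
\mathcal E<G+\rho H/2\qquad\text{whenever }H>0 .
\end{equation}

Let $N_k'=\binom{n-2+k}{n-2}=\frac{n-1}{n-1+k}N_k$. This sequence is nondecreasing, and $\sum_{i\leq k}N_i'=N_k$. Lemma \ref{lem:slice} gives
\begin{equation}\label{eq:ek}
e_k\leq\frac{241N_k'}{b}(1-q(k)),\qquad\text{and so}\qquad e_k\leq\frac C\rho(1-q(k))\ \text{ for }k\leq d+\rho .
\end{equation}
(For $k=0$ this is trivial, as $q(0)=1$.) Combining \eqref{eq:ek} with \eqref{eq:cheb}, we get for $1\leq t\leq\rho$
\begin{equation}\label{eq:low}
\sum_{k\leq d-t}e_k\leq CH+\frac C\rho\sum_{d-\rho<k\leq d-t}\frac{H\rho^2}{(d-k)^2}\leq\frac{C\rho H}t .
\end{equation}

\medskip
\noindent\emph{Step 2: bodies far from the simplex.} By the second inequality in \eqref{eq:hyp},
\[
\sum_{k>d}(k-d)N_kp_k\leq\sum_{k\leq d}(d-k)N_k\leq\int_0^dB(y)\,dy\leq2\rho B(d).
\]
Let $R\geq1$. Using this for $k>d+R\rho$, and \eqref{eq:ek} for the other $k$, gives
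\begin{equation}\label{eq:crude}
\mathcal E\leq Ce^R+2\rho/R .
\end{equation}
With $R=\frac12\log\rho$, inequality \eqref{eq:volume} follows from \eqref{eq:amgm}, \eqref{eq:crude} and the identity in \eqref{eq:balance}.

Define the absolute constant $H_0$ by $4\sqrt{H_0/\delta_0}=\frac1{256}$. If $H\geq H_0$, then \eqref{eq:crude} with $R=8/H_0$ proves \eqref{eq:goal}. From now on $0<H<H_0$.

\medskip
\noindent\emph{Step 3: the boundary of $K$ is spread over many slices.} Put $s=1+4\rho\sqrt{H/\delta_0}$, so that $1\leq s\leq\rho/128$. By \eqref{eq:cheb},
\[
q(d-s)\geq1-\delta_0,\qquad q(d+s)\leq\delta_0 .
\]
Thus \eqref{eq:decay} gives $q(r)\leq e^{-(r-d+s)/(2s)}$ for $r\geq d+s$. Lemma \ref{lem:tail} with $r=d-s$ now yields
\[
p_k\leq8e^{-(k-d)/(8s)}\qquad\text{for }k\geq d+3s,
\]
and the same bound is trivial for $d\leq k<d+3s$. For $k\geq d$ we also have $p_k-q(k)\leq241/\rho$, by \eqref{eq:ek}. Take the geometric mean of these two bounds with weights $\frac18$ and $\frac78$. Together with \eqref{eq:sizes}, this gives
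\[
e_k\leq C\rho^{-7/8}e^{-(k-d)/(128s)}\qquad\text{for }k\geq d .
\]
By \eqref{eq:ek}, and by \eqref{eq:low} with $t=s$, we have $\sum_{k<d}e_k\leq Cs/\rho+C\rho H/s\leq Cs/\rho$. Altogether,
\begin{equation}\label{eq:middle}
\mathcal E\leq Cs\rho^{-7/8}.
\end{equation}
If $s\geq\rho^{1/4}$, then $\rho H\geq cs^2/\rho\geq cs\rho^{-3/4}$, and \eqref{eq:goal} follows.

\medskip
\noindent\emph{Step 4: the boundary of $K$ is concentrated near one slice.} Suppose finally that $s<\rho^{1/4}$. Then $H\leq\rho^{-3/2}$, and $\mathcal E\leq C\rho^{-5/8}$ by \eqref{eq:middle}. Here we use the gain $G$ from rounding.

Let $j$ be the largest integer with $q(j)\geq1-\delta_0$, so that $|j-d|\leq2s$. Put $k_0=\lceil d-\rho\rceil$. By \eqref{eq:sizes} and the convexity of $B$,
\begin{equation}\label{eq:G}
G\geq c\sum_{k\geq k_0}\big(q(k+\tfrac18)-q(k+1)\big).
\end{equation}
By \eqref{eq:mid}, the $k$-th term is at least $\sqrt{q(k+1)}\,\big(\sqrt{q(k)}-\sqrt{q(k+1)}\big)$. Summing over $k_0\leq k<l$, we find
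\[
G\geq c\sqrt{q(l)}\,\big(\sqrt{q(k_0)}-\sqrt{q(l)}\big)\qquad\text{for every integer }l\geq k_0 .
\]
By \eqref{eq:cheb}, $q(k_0)\geq1-CH\geq1-\delta_0/2$. Taking $l=j$ gives the first inequality below. Taking $l=j+1$ gives $q(j+1)\leq CG$, and then the term $k=j$ of \eqref{eq:G} gives the second:
\begin{equation}\label{eq:gain}
1-q(j)\leq C(G+H),\qquad\tau:=q(j+\tfrac18)\leq C_1G .
\end{equation}

Let $\tau_0\leq\frac14$ be a small absolute constant, chosen below. If $\tau\geq\tau_0$, then $G\geq\tau_0/C_1>\mathcal E$ for large $\rho$, and we are done.

Suppose $\tau<\tau_0$. By \eqref{eq:decay} with $r_0=j$ and $r_1=j+\frac18$, we have $q(j+i/2)\leq(2\tau)^{4i}$ for $i\geq1$. Lemma \ref{lem:tail} with $r=j$ gives $p_{j+i}\leq8(2\tau)^{2i}$. Since $N_{j+i}\leq C2^ib$, we obtain
\[
\sum_{k>j}e_k\leq C_2\tau^2\leq C_1C_2\tau_0\,G .
\]
Here $C_1$ and $C_2$ do not depend on $\tau_0$, and we choose $\tau_0$ so that $C_1C_2\tau_0\leq\frac12$.

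For the remaining slices, use \eqref{eq:low} with $t=\sqrt\rho$. There are at most $2\sqrt\rho$ integers in $(d-\sqrt\rho,j]$, and for these we use \eqref{eq:ek} and \eqref{eq:gain}. This gives
\[
\sum_{k\leq j}e_k\leq C\sqrt\rho\,H+\frac C{\sqrt\rho}(1-q(j))\leq\frac C{\sqrt\rho}\,(G+\rho H).
\]
For large $\rho$ the last two estimates imply \eqref{eq:goal}.
\end{proof}

To see that a linear threshold is needed in Theorem \ref{thm:lattice}, let $D\geq1$ be an integer and take
\[
K=\Big\{x\in\R^n_+:\frac{x_1+\dots+x_{n-1}}{D}+x_n\leq1\Big\},\qquad A=K\cap\Z^n,\qquad d=\frac{(n-1)D+1}{n}.
\]
Then \eqref{eq:hyp} holds, and $\#A=\binom{n-1+D}{n-1}+1$. If $n\to\infty$ and $D/n\to\rho\in(0,1)$, then
\[
\#A\Big/\binom{n+d}n\longrightarrow\frac{(1+1/\rho)^\rho}{1+\rho}>1 .
\]
We do not claim that this body comes from a shrinker. The example shows that \eqref{eq:hyp} alone cannot answer Question \ref{q} for all real $d$.

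\section{Dimension estimates and rigidity}

We return to the notation of Section 2. For the equality case we use two more known facts.
\begin{itemize}
\item A complete gradient K\"ahler Ricci shrinker is simply connected \cite[Proposition 3.10]{SZ}.
\item A complete gradient Ricci shrinker has everywhere positive scalar curvature unless it is the Gaussian soliton \cite{Ch,PRS}.
\end{itemize}

\begin{prop}\label{prop:rigid}
Suppose that $d$ is an integer, $K=d\Sigma$ and $A_1=K\cap\Z^n$. Then $M$ splits off a Gaussian factor $\C^n$.
\end{prop}

\begin{proof}
The hypothesis implies $A_l=ld\Sigma\cap\Z^n$ for all $l$. Write $\kappa_l=\kappa(V^l)$ and $w_l=w(V^l)$. Then $\kappa_l=\frac n{n+1}ld\,\#A_l$. By \eqref{eq:powers},
\[
w_l\leq\sum_{a\in A_l}d\,\lceil|a|/d\rceil\leq\kappa_l+d\,\#A_l .
\]
Hence
\begin{equation}\label{eq:small}
0\leq\frac{w_l-\kappa_l}{\kappa_l}\leq\frac2l .
\end{equation}

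Outside a proper analytic subset, the differentials of $V$ span a subbundle $\mathcal F\subset\Omega$ of rank $n$. At general points the leading terms of $V^l$ fill $\operatorname{Sym}^j\mathcal F$ for $0\leq j\leq ld$. So the tensor $W_l=W_{V^l}$ of Lemma \ref{lem:wronskian} spans
\[
\bigotimes_{j\leq ld}\det\operatorname{Sym}^j\mathcal F\cong(\det\mathcal F)^{\otimes\kappa_l/n}.
\]
This natural isomorphism multiplies norms by a constant. By the Riemann extension theorem, we may therefore regard $W_l$ as a holomorphic section of $(\Lambda^n\Omega)^{\otimes\kappa_l/n}$ on all of $M$, still homogeneous of degree $w_l$.

If $\theta$ is a local frame of $\det\mathcal F$, then $|\n^\perp W_l|^2/|W_l|^2=\frac{\kappa_l}n|\n^\perp\theta|^2/|\theta|^2$. Letting $l\to\infty$ in \eqref{eq:mass} and \eqref{eq:small} gives $\n^\perp\theta=0$. So the orthogonal projection onto $\mathcal F$ is parallel outside an analytic subset. Being bounded, it is weakly parallel on $M$, and hence extends to a parallel projection.

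By de Rham's theorem, $M=M_1\times M_2$ as a K\"ahler manifold, where $\mathcal F$ is the cotangent bundle of $M_1$. The mixed Hessian of $f$ vanishes, so both factors are complete shrinkers. Let $S_1$ be the scalar curvature of $M_1$.

Let $p$ be a minimum point of $f$. Near $p$, fix a nowhere vanishing holomorphic $n$-form $\theta$ on $M_1$, and write $W_l=h_l\,\theta^{\otimes\kappa_l/n}$. We have $\mathcal L_{\n f}\theta=\sigma\theta$ for a holomorphic function $\sigma$, and the soliton equation gives $\sigma(p)=\frac12(n-S_1(p))$. Homogeneity of $W_l$ means that
\[
\n f(h_l)=\Big(\frac{w_l}2-\frac{\kappa_l}n\sigma\Big)h_l .
\]
Let $o_l$ be the vanishing order of $h_l$ at $p$. The leading term of $h_l$ is an eigenvector for the linearization of $\n f$ at $p$, acting on homogeneous polynomials of degree $o_l$. Hence
\[
\frac{w_l-\kappa_l}2+\frac{\kappa_l}{2n}S_1(p)\leq C_M\,o_l,
\]
where $C_M$ denotes constants independent of $l$.

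Near $p$ we have $\mu_{W_l}=\Delta\log|h_l|^2$, because $\n^\perp W_l=0$. By Lelong's inequality, the mass of this measure on a fixed small ball about $p$ is at least $o_l/C_M$. So \eqref{eq:mass} gives $o_l\leq C_M(w_l-\kappa_l)$. Dividing by $\kappa_l$ and using \eqref{eq:small}, we conclude that $S_1(p)\leq0$. Thus $M_1$ is the Gaussian soliton $\C^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\dim\cO_d=\#A_1$, the inequality in (b) follows from Proposition \ref{prop:body} and Theorem \ref{thm:lattice}. If equality holds, then $d$ is an integer and Proposition \ref{prop:rigid} gives the splitting. Conversely, if $d$ is an integer and $M$ has a factor $\C^n$, the polynomials on this factor give equality.

Part (a) follows from (b), because $\binom{n+d}n<\binom{m+d}m$ for $0\leq n<m$, and $\cO_d=\C$ when $n=0$.

For (c), if $n<m$ then $\dim\cO_d\leq\binom{m-1+d}{m-1}\leq\frac md\binom{m+d}m$. If $n=m$, then $V^{\lfloor t/d\rfloor}\subset\cO_t$ implies $m!\vol(K)/d^m\leq\nu$, and we apply \eqref{eq:volume}.
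\end{proof}

Finally we record the weaker bound mentioned in the introduction. For any integer $d\geq1$, the second inequality in \eqref{eq:hyp} and the jet count of \cite{LZ} give
\[
\dim\cO_d\leq\sum_{a\in A_1}(d+1-|a|)\leq\sum_{a\in d\Sigma\cap\Z^n}(d+1-|a|)=\binom{n+1+d}{n+1}.
\]
So for integer growth orders, this paper leaves the inequality in Question \ref{q} undecided only when $2\leq d<C_0m$ and $\cO_d$ contains $m$ independent functions.

\end{document}
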